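\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\bE{\mathbb{E}}
\newcommand\tX{\tilde{X}}
\newcommand\dist{\mathrm{dist}}
\newcommand\Lip{\mathrm{Lip}}
\newcommand\re{\operatorname{Re}}
\newcommand\osc{\operatorname{osc}}
\newcommand\eps{\epsilon}
\newcommand\pd{\partial}
\newcommand\co{\colon}
\newcommand\ip[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We extend Corlette's theorem to arbitrary von Neumann algebras. A representation of the fundamental group of a compact Riemannian manifold has a harmonic metric if and only if it and its dual satisfy a Szeg\H{o} inequality along Brownian motion. The proof solves the non-linear heat equation for metrics by least squares on Wiener space, and uses no trace. Approximately harmonic metrics exist for all representations in all $C^*$-algebras precisely when the universal cover is Liouville. For a compact Riemann surface of genus at least two, the harmonic Hilbert representations determine the point of Teichm\"uller space.
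\end{abstract}

\title{Harmonic metrics with operator coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In \cite{Cor} and \cite{Don1}, Corlette and Donaldson established the first half of non-abelian Hodge theory: a local system of finite rank on a compact Riemannian manifold $X$ has a harmonic metric exactly when it is semisimple. If $X$ is K\"ahler, the metric is pluriharmonic and produces a Higgs bundle \cite{Sim}.

Pridham \cite{Pri} introduced harmonic bundles with coefficients in a $C^*$-algebra, and showed that they are the representations of a pro-$C^*$-algebra $E^J_{X,x}$. This left open which local systems $E^J_{X,x}$ sees. In \cite[Remark 3.12]{Pri} he asked whether the theory extends to general $C^*$-algebras. He observed that the known proofs depend on compactness of the unitary group, and suggested that the heat equation might still give asymptotic homomorphisms.

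There are two difficulties. Without a trace there is no energy to minimise, and the space of inner products with its operator norm metric is neither locally compact nor CAT(0). The methods of \cite{KS} for infinite-dimensional targets therefore do not apply.

Our starting point is that the heat equation for metrics is the solution of a linear problem. Let $x_t$ be Brownian motion on the universal cover, started at $x$, and complexify the noise which drives it. If $h_t$ solves the heat equation, then
\[
 \ip{h_t(x)v}{v}=\min_F\ \bE\ip{h_0(x_t)F}{F},
\]
where $F$ ranges over the terminal values of holomorphic martingales starting at $v$. We have not seen this formula before, even for matrices. It makes the flow monotone and concave in the initial metric, and these two properties replace compactness. It also turns boundedness of the flow into a pair of inequalities involving only the monodromy and Brownian motion. These inequalities take the place of semisimplicity.

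The formula is modelled on the theorems of Szeg\H{o} and Wiener--Masani \cite{WM}, with Varopoulos' holomorphic martingales \cite{Var} as the Hardy space. The relation between factorisation and Dirichlet problems for Hermitian metrics appears in \cite{Don2,CS}, and for Hilbert bundles over Riemann surfaces in \cite{Lem,Wu}. Kendall \cite{Ken} and Picard \cite{Pic} constructed harmonic maps from manifold-valued martingales, and our verification of the formula is the completion of squares from stochastic control \cite{Bis}. For locally compact targets, \cite{BH,RS} give sufficient conditions for a map to lie at bounded distance from a harmonic one.

The paper is organised as follows. In \S\ref{heatsn} we solve the heat equation over any $C^*$-algebra, with estimates independent of the algebra. In \S\ref{wienersn} we prove the formula above (Theorem \ref{formula}).

The main result is Theorem \ref{main} in \S\ref{corsn}, which characterises the harmonic representations in every von Neumann algebra. It follows that uniformly bounded representations are harmonic, as are direct summands of harmonic representations (Corollary \ref{summands}). On the circle, it is a criterion for an operator to be similar to a normal one (Example \ref{circle}).

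In \S\ref{approxsn} we return to $C^*$-algebras. Theorem \ref{minimax} identifies the least possible tension of a metric with the escape rate of the flow. Theorem \ref{liouville} shows that this vanishes for all representations if and only if the universal cover has no non-constant bounded harmonic functions. On flat tori, the heat equation does give asymptotic homomorphisms (Proposition \ref{tori}).

Finally, \S\ref{curvesn} concerns Riemann surfaces and their products. Theorem \ref{torelli} recovers a marked surface of genus at least two from the map $\pi_1(X,x)\to E^J_{X,x}$, without using the circle action. Proposition \ref{failure} shows that a flat Hilbert bundle need not determine its Higgs bundle, and that harmonic metrics need not be pluriharmonic. Thus \cite[Proposition 3.1 and Lemma 2.34]{Pri} require a restriction on the coefficient algebra. Propositions \ref{failure} and \ref{elliptic} also rule out the product formula and the commutativity for tori considered in \cite[Remark 3.18]{Pri}.

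We do not characterise the \emph{pluriharmonic} representations in complex dimension at least two, and we obtain no new restrictions on K\"ahler groups.

\subsection*{Notation}

Fix a compact connected Riemannian manifold $X$ of dimension $m$, without boundary. Write $\tX$ for its universal cover, $o\in\tX$ for a basepoint, and $\Gamma$ for the group of deck transformations. We omit the basepoint from $E^J_X$. Set $\Delta=\mathrm{div}\,\mathrm{grad}$ and $P_t=e^{t\Delta/2}$, and write $\nabla_1,\ldots,\nabla_m$ for derivatives along an orthonormal frame.

All $C^*$-algebras $B$ are unital and complex, and $B_{++}$ is the set of positive invertible elements. Smoothness of $B$-valued functions refers to the norm topology. We write $L(H)$ for the bounded operators on a Hilbert space $H$.

For $h,k\in B_{++}$, the Thompson distance $d_T(h,k)$ is the least $s\ge 0$ with $e^{-s}k\le h\le e^sk$. For $B_{++}$-valued functions, $d_T$ denotes the supremum of the pointwise distances.

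\section{The heat equation over a $C^*$-algebra}\label{heatsn}

Fix a $C^*$-algebra $B$ and a homomorphism $\rho\co\Gamma\to B^{\times}$. Its dual is $\check\rho(\gamma):=(\rho(\gamma)^*)^{-1}$.

\subsection{Metrics and tension}

\begin{definition}
A \emph{metric} on $\rho$ is a smooth map $h\co\tX\to B_{++}$ with $\rho(\gamma)^*h(\gamma x)\rho(\gamma)=h(x)$. Set
\[
 \vartheta_i:=-\tfrac12h^{-1}\nabla_ih,\qquad
 Q(h):=\tfrac12\Big(\Delta h-\sum_i(\nabla_ih)h^{-1}(\nabla_ih)\Big).
\]
The \emph{tension} $\tau(h)$ is the least $\lambda\ge0$ with $-\lambda h\le Q(h)\le\lambda h$. We call $h$ \emph{harmonic} if $Q(h)=0$, and we call $\rho$ harmonic if it has a harmonic metric.
\end{definition}

Metrics exist by partitions of unity. By equivariance, $h^{\pm1}$ and their derivatives grow at most exponentially on $\tX$.

The decomposition of the flat connection determined by $h$ is $d=d^++\vartheta$, and $(d^+)^*\vartheta=h^{-1}Q(h)$. Thus the harmonic functor of \cite[\S2.5]{Pri} sends $B$ to the set of pairs $(\rho,h)$ with $Q(h)=0$ and $h(o)=1$. By \cite[Proposition 2.36]{Pri}, these pairs are the $*$-homomorphisms $E^J_X\to B$. On a Riemann surface, the harmonic and pluriharmonic equations are the same, and depend only on the conformal structure.

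For constant $g\in B^\times$, direct calculation gives
\begin{equation}\label{symm}
 Q(g^*hg)=g^*Q(h)g,\qquad Q(h^{-1})=-h^{-1}Q(h)h^{-1}.
\end{equation}
Note that $h^{-1}$ is a metric on $\check\rho$.

\begin{definition}
Given a $*$-representation of $B$ on $H$, and $v,w_1,\ldots,w_m\in H$, define
\[
 q_h(v,w):=\tfrac12\ip{(\Delta h)v}{v}+2\sum_i\re\ip{(\nabla_ih)v}{w_i}+2\sum_i\ip{hw_i}{w_i}.
\]
\end{definition}

This expression is linear in $h$. Expanding the square gives
\begin{equation}\label{square}
 q_h(v,w)=\ip{Q(h)v}{v}+2\sum_i\|h^{1/2}(w_i-\vartheta_iv)\|^2 .
\end{equation}
Hence $\ip{Q(h)v}{v}=\min_wq_h(v,w)$. In particular, $Q(\int h_t\,dt)\ge\int Q(h_t)\,dt$ for any smooth family of metrics on a compact interval.

\begin{lemma}\label{ellipticity}
If $h\le k$ near $x$ and $h(x)v=k(x)v$, then $\ip{Q(h)v}{v}\le\ip{Q(k)v}{v}$ at $x$.
\end{lemma}
\begin{proof}
Put $N=k-h$, take normal co-ordinates $y$ at $x$, and set $v(y)=v+\sum y_iw_i$. The function $\psi(y)=\ip{N(y)v(y)}{v(y)}$ has a minimum at $0$, so
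\[
 q_N(v,w)=\tfrac12\Delta\psi(0)+\sum_i\ip{Nw_i}{w_i}\ge0 .
\]
Thus $q_h(v,w)\le q_k(v,w)$ for all $w$, and we minimise over $w$.
\end{proof}

\subsection{The comparison principle}

We will consider families of metrics satisfying
\begin{equation}\label{flow}
 \pd_th=Q(h)+a-hbh .
\end{equation}
Here either $a=b=0$, in which case we call \eqref{flow} the \emph{heat equation}, or $a$ and $b$ are fixed metrics on $\rho$ and $\check\rho$. The second case is only needed for Theorem \ref{minimax}. A smooth family of metrics is a \emph{subsolution} if it satisfies \eqref{flow} with $\le$, and a \emph{supersolution} if it does so with $\ge$.

\begin{lemma}\label{comparison}
If $h$ is a subsolution and $k$ a supersolution on $[0,T]$, with $h_0\le k_0$, then $h_t\le k_t$ for all $t\in[0,T]$.
\end{lemma}
\begin{proof}
For $\eps>0$, the family $k'=e^{\eps(1+t)}k$ satisfies
\[
 \pd_tk'\ge\eps k'+Q(k')+a-k'bk',
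\]
and $k'_0-h_0\in B_{++}$. Suppose that $k'-h$ leaves $B_{++}$. By compactness of $X$ there is a first time $t>0$ at which it does so, say at the point $x$. At that time $k'-h\ge0$ everywhere, and some state of $B$ vanishes on $(k'-h)(x)$.

The GNS construction gives a unit vector $v$ with $k'(x)v=h(x)v$, and then $\ip{\pd_t(k'-h)v}{v}\le0$ at $(x,t)$. On the other hand $\ip{k'bk'v}{v}=\ip{hbhv}{v}$, so Lemma \ref{ellipticity} gives $\ip{\pd_t(k'-h)v}{v}\ge\eps\ip{k'v}{v}>0$. This contradiction shows that $h\le k'$, and we let $\eps\to0$.
\end{proof}

\subsection{Regularity and existence}

Our estimates rest on the following form of Kantorovich's inequality.

\begin{lemma}\label{kantorovich}
Let $h,p,p'\in B_{++}$ and $s,\eta\ge0$ satisfy
\[
 p+p'\le2\cosh s,\qquad h\le e^\eta p,\qquad h^{-1}\le e^\eta p'.
\]
Then $d_T(h,p/\cosh s)\le\eta+\log\cosh s$.
\end{lemma}
\begin{proof}
Functional calculus gives $p'\le2\cosh s-p\le(\cosh s)^2p^{-1}$. Therefore $e^{-\eta}(\cosh s)^{-2}p\le h\le e^\eta p$.
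\end{proof}

For $z=(x,t)$, let $C_r(z)$ be the product of the ball of radius $r$ about $x$ with $(t-r^2,t]$. We only use radii smaller than $1$ and than half the injectivity radius.

\begin{proposition}\label{interior}
Let $h$ be a smooth solution of \eqref{flow} on $C_R(z_0)$, with $A^{-1}\le h\le A$ for a real number $A$. Then each derivative of $h$ is bounded on $C_{R/4}(z_0)$. The bounds depend only on $X$, $R$, $A$ and bounds for $a,b$ and their derivatives, and not on $B$.
\end{proposition}
\begin{proof}
Write $\mathcal{L}=\pd_t-\frac12\Delta$, and write $C$ for constants with the permitted dependence. The linear estimates for $\mathcal L$ in supremum and H\"older norms hold for $B$-valued functions, as we see by composing with linear functionals of norm one.

We first find a modulus of continuity. By \eqref{flow} and \eqref{symm}, we have $\mathcal Lh\le C$ and $\mathcal L(h^{-1})\le C$. Fix $z\in C_{3R/4}(z_0)$. For $r\le R/4$, let $\omega(r)$ be the infimum of $d_T(h|_{C_r(z)},c)$ over all constants $c\in B_{++}$, so $\omega(r)\le\log A$.

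Take $\omega(r)<s\le1+\log A$ and a constant $c$ within distance $s$ of $h|_{C_r(z)}$. Since $\|c^{\pm1}\|\le C$, we may replace $h$ with $c^{-1/2}hc^{-1/2}$, and assume that $e^{-s}\le h\le e^s$ on $C_r(z)$. Let $p,p'$ solve $\mathcal Lp=\mathcal Lp'=0$ on $C_r(z)$, agreeing with $h,h^{-1}$ on the parabolic boundary. They are given by integration against caloric measure. The maximum principle gives
\[
 e^{-s}\le p,p'\le e^s,\qquad p+p'\le2\cosh s,\qquad h\le p+Cr^2,\qquad h^{-1}\le p'+Cr^2 .
\]
For $\sigma\le\frac12$, the interior derivative estimates show that $p$ and $p'$ vary by at most $C\sigma s$ on $C_{\sigma r}(z)$. We may therefore apply Lemma \ref{kantorovich} there, using the constants $p(z),p'(z)$ and $\eta=C(\sigma s+r^2)$. This yields
\[
 \omega(\sigma r)\le\log\cosh\omega(r)+C\sigma\omega(r)+Cr^2 .
\]
There is $\kappa<1$ with $\log\cosh s\le\kappa s$ on $[0,\log A]$. Choosing $\sigma$ with $\kappa+C\sigma<1$ and iterating, we get $\omega(r)\le Cr^\alpha$ for some $\alpha\in(0,1)$. Thus the norm oscillation of $h$ on $C_r(z)$ is at most $Cr^\alpha$.

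Next we bound the gradient. Let $\delta(z)$ be the parabolic distance from $z$ to the parabolic boundary of $C_{R/2}(z_0)$. Choose $z$ in that cylinder maximising $\delta(z)\|\nabla h(z)\|$, and put $g=\|\nabla h(z)\|$. For $r\le\delta(z)/2$, we have $\|\nabla h\|\le2g$ on $C_r(z)$, so
\[
 g\le C\Big(r^{-1}\osc_{C_r(z)}h+r\sup_{C_r(z)}\|\mathcal Lh\|\Big)\le C_1\big(r^{\alpha-1}+r(g^2+1)\big).
\]
Either $\delta(z)g\le 1/C_1$, or we may take $r=1/(2C_1g)$. In the second case $g\le C(g^{1-\alpha}+g^{-1})$, so $g\le C$. In both cases $\delta(z)g\le C$.

Thus $\mathcal Lh$ is bounded on smaller cylinders, so $\nabla h$ is H\"older continuous. The Schauder estimates now bound the higher derivatives inductively.
\end{proof}

\begin{proposition}\label{existence}
For every metric $h_0$, equation \eqref{flow} has a unique solution $(h_t)_{t\ge0}$. Solutions of the heat equation satisfy
\[
 d_T(h_t,k_t)\le d_T(h_0,k_0),\qquad d_T(h_t,h_0)\le t\,\tau(h_0),
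\]
and $h_t^{-1}$ solves the heat equation for $\check\rho$.
\end{proposition}
\begin{proof}
Equation \eqref{flow} is semilinear with scalar principal part. By the Gaussian bounds for the heat kernel, $P_t$ acts on the Banach spaces of equivariant self-adjoint $C^j$ functions, normed on a compact set whose translates cover $\tX$. For $t\le1$, it maps $C^{j-1}$ to $C^j$ with norm $O(t^{-1/2})$. The usual iteration in Duhamel's formula therefore gives a smooth solution for a short time. This continues as long as $h^{\pm1}$ and the derivatives of $h$ stay locally bounded.

For large $\lambda$, the families $e^{-\lambda t}h_0$ and $e^{\lambda t}h_0$ are a subsolution and a supersolution. Lemma \ref{comparison} thus bounds $h^{\pm1}$ on bounded time intervals, and Proposition \ref{interior} bounds the derivatives. So the solution exists for all time, and Lemma \ref{comparison} gives uniqueness.

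For the heat equation we may take $\lambda=\tau(h_0)$, and positive scalar multiples of solutions are solutions. This gives the two inequalities. The last statement follows from \eqref{symm}.
\end{proof}

\section{Least squares on Wiener space}\label{wienersn}

\subsection{Holomorphic martingales}

Let $W,W'$ be independent standard Brownian motions in $\R^m$, and put $Z=W+\sqrt{-1}\,W'$. All processes are adapted to the filtration of $Z$. Given $x\in\tX$ and an orthonormal frame at $x$, let $x_s$ be the stochastic development of $W$ (see \cite{Hsu}). This is Brownian motion on $\tX$, and in its parallel frame we have
\[
 df(x_s)=\sum_i\nabla_if\,dW^i+\tfrac12\Delta f\,ds .
\]
Since $\tX$ has bounded curvature, $\sup_{s\le t}\dist(x,x_s)$ has all exponential moments.

\begin{definition}
For a Hilbert space $H$, let $\mathcal O_t(H)$ be the space of terminal values $F=F_t$ of $H$-valued It\^o integrals
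\[
 F_s=v+\sum_i\int_0^sw_i\,dZ^i,\qquad v\in H,
\]
for which $\sup_{s\le t}\|F_s\|$ has all moments. We call such $F$ \emph{holomorphic}.
\end{definition}

Note that $\bE F=v$. By the Burkholder--Davis--Gundy inequality, $\int_0^t\|w_i\|^2ds$ also has all moments.

\begin{definition}
Let $K$ be an $L(H)_{++}$-valued function of $(W_s)_{s\le t}$, with $\|K\|$ having all moments. Its \emph{Szeg\H{o} mean} is the function
\[
 S_K(v):=\inf\{\bE\ip{KF}{F}\,:\,F\in\mathcal O_t(H),\ \bE F=v\}.
\]
\end{definition}

\begin{lemma}\label{outer}
If $K'\le e^uK$ for a square-integrable function $u\ge0$ of $(W_s)_{s\le t}$, then $S_{K'}\le e^{\bE u}S_K$.
\end{lemma}
\begin{proof}
Write $u=\bE u+\sum_i\int_0^tu_i\,dW^i$, with $u_i$ real, and set
\[
 f_s=\exp\Big(-\tfrac12\sum_i\int_0^su_i\,dZ^i\Big).
\]
Then $\bE u-\log|f_s|^2$ is a conditional expectation of $u$, so is non-negative. Thus $f$ is bounded, and $|f_t|^2=e^{\bE u-u}$.

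The covariations $[Z^i,Z^j]$ vanish, so It\^o's formula shows that $f_t$ is holomorphic. It also shows that $f_tF\in\mathcal O_t(H)$ and $\bE(f_tF)=\bE F$ for all $F\in\mathcal O_t(H)$. Finally, $\ip{K'f_tF}{f_tF}\le e^{\bE u}\ip{KF}{F}$.
\end{proof}

\subsection{Solving the heat equation}

\begin{theorem}\label{formula}
Let $B\subset L(H)$ be a $C^*$-algebra, and let $h_t$ solve the heat equation for $\rho\co\Gamma\to B^\times$. Then for all $x\in\tX$, $t\ge0$ and $v\in H$,
\[
 \ip{h_t(x)v}{v}=\min\{\bE\ip{h_0(x_t)F}{F}\,:\,F\in\mathcal O_t(H),\ \bE F=v\}.
\]
\end{theorem}
\begin{proof}
Given $F\in\mathcal O_t(H)$ with mean $v$, set $M_s=\ip{h_{t-s}(x_s)F_s}{F_s}$. We have $d[Z^i,\bar Z^j]=2\delta_{ij}ds$ and $d[W^i,Z^j]=\delta_{ij}ds$. By It\^o's formula and \eqref{square}, the drift of $M$ is
\[
 q_h(F_s,w)-\ip{(\pd_th)F_s}{F_s}=2\sum_i\|h^{1/2}(w_i-\vartheta_iF_s)\|^2\ge0,
\]
where $h$ and $\vartheta$ are evaluated at $x_s$ and time $t-s$. The martingale part of $dM$ is
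\begin{equation}\label{martingale}
 \sum_i\Big(\ip{(\nabla_ih)F_s}{F_s}\,dW^i+2\re\ip{hw_i\,dZ^i}{F_s}\Big).
\end{equation}
Since $h$ and $\nabla h$ grow at most exponentially, our moment conditions make this a true martingale. Therefore $\bE M_t\ge M_0$, so $\ip{h_t(x)v}{v}$ is a lower bound.

To attain it, solve the linear equation
\[
 dF_s=\sum_i\vartheta_iF_s\,dZ^i,\qquad F_0=v .
\]
The coefficients are bounded while $x_s$ remains in a compact set, so the solution exists on $[0,t]$. The drift of $M$ now vanishes. So does \eqref{martingale}, because $h\vartheta_i=-\frac12\nabla_ih$ is self-adjoint. Thus $M$ is constant. In particular $\|F_s\|^2\le M_0\|h_{t-s}(x_s)^{-1}\|$, so $F\in\mathcal O_t(H)$, and $\bE M_t=M_0$.
\end{proof}

\begin{remark}
When $B$ is a matrix algebra, the minimiser is $Gv$ for an invertible holomorphic matrix $G$ of mean $1$. Constancy of $M$ then says that $G^*h_0(x_t)G=h_t(x)$. In other words, the harmonic map heat flow is the constant term in the Wiener--Masani factorisation of $h_0(x_t)$.
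\end{remark}

\section{Corlette's theorem for von Neumann algebras}\label{corsn}

\subsection{Szeg\H{o} inequalities}

Choose a relatively compact Borel fundamental domain $D\subset\tX$, and define the random element $\gamma_t\in\Gamma$ by $x_t\in\gamma_tD$.

\begin{definition}
A representation $\rho\co\Gamma\to L(H)^\times$ satisfies the \emph{Szeg\H{o} inequality} if there is a constant $C$ with
\[
 \|\bE F\|^2\le C\,\bE\|\rho(\gamma_t)^{-1}F\|^2
\]
for all starting points $x\in D$, all $t\ge0$ and all $F\in\mathcal O_t(H)$.
\end{definition}

\begin{theorem}\label{main}
Let $B\subset L(H)$ be a von Neumann algebra. For a homomorphism $\rho\co\Gamma\to B^\times$, the following are equivalent:
\begin{enumerate}
\item $\rho$ has a harmonic metric with values in $B$;
\item $\rho$ has a harmonic metric with values in $L(H)$;
\item $\sup_td_T(h_t,h_0)<\infty$ for one, and hence every, solution of the heat equation;
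\item $\rho$ and $\check\rho$ both satisfy the Szeg\H{o} inequality.
\end{enumerate}
\end{theorem}
\begin{proof}
The implication (1)$\Rightarrow$(2) is trivial. By Proposition \ref{existence} applied to $L(H)$, any two solutions remain a bounded distance apart. Since a harmonic metric is a constant solution, (2) implies (3).

By equivariance, $\ip{h_0(x_t)F}{F}$ is bounded above and below by fixed positive multiples of $\|\rho(\gamma_t)^{-1}F\|^2$. Theorem \ref{formula} therefore shows that $\rho$ satisfies the Szeg\H{o} inequality if and only if $h_t\ge c\,h_0$ for some $c>0$ and all $t$. Likewise, $\check\rho$ satisfies it if and only if $h_t^{-1}\ge c\,h_0^{-1}$ for some $c>0$ and all $t$. Thus (3) and (4) are equivalent.

It remains to show that (3) implies (1). Take a $B$-valued solution $h_t$. By Proposition \ref{interior}, its derivatives are bounded on compact subsets of $\tX$, uniformly for $t\ge1$. The same is then true of the averages
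\[
 k^{(n)}:=\frac1n\int_1^{n+1}h_t\,dt .
\]
Let $k$ be their pointwise limit in the weak operator topology, along a free ultrafilter. It takes values in $B$, is equivariant, and lies at bounded distance from $h_0$. By the Arzel\`a--Ascoli theorem, each matrix coefficient converges locally with all its derivatives. The bounds on these derivatives are uniform over unit vectors, so Taylor's theorem shows that $k$ is smooth in norm. Thus $k$ is a metric.

Since $q$ is linear in the metric, \eqref{square} gives
\[
 q_{k^{(n)}}(v,w)\ge\frac1n\int_1^{n+1}\ip{Q(h_t)v}{v}\,dt=\frac1n\ip{(h_{n+1}-h_1)v}{v}.
\]
In the limit, $q_k(v,w)\ge0$ for all $v,w$. Hence $Q(k)\ge0$.

Now let $k_t$ solve the heat equation with $k_0=k$. The constant family $k$ is a subsolution, so $k\le k_s$, and hence $k_t\le k_{t+s}$ by Lemma \ref{comparison}. By (3), the family $k_t$ is bounded at each point. It therefore increases to a strong limit $h$, which is $B$-valued and equivariant.

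Proposition \ref{interior} again gives local bounds on all derivatives, uniformly for $t\ge1$. So $h$ is a metric, and for each $v\in H$ the convergence $k_tv\to hv$ is locally uniform. By interpolation, all the spatial derivatives of $k_tv$ converge too. The identity $k_t^{-1}-h^{-1}=k_t^{-1}(h-k_t)h^{-1}$ gives strong convergence of the inverses. Multiplication is strongly continuous on bounded sets, so $Q(k_t)\to Q(h)$ strongly.

The derivative of the bounded function $t\mapsto\ip{k_t(x)v}{v}$ thus tends to $\ip{Q(h)(x)v}{v}$. This limit must be zero, so $h$ is harmonic.
\end{proof}

When $H$ is finite-dimensional, comparison with \cite{Cor} shows that condition (4) is equivalent to semisimplicity.

\subsection{Consequences}

The equivalence of (1) and (2) says that a harmonic metric can always be found in the von Neumann algebra generated by the monodromy, if it exists at all. No conditional expectation onto that algebra is required.

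\begin{corollary}\label{summands}
Every uniformly bounded representation of $\Gamma$ on a Hilbert space is harmonic. The image of a bounded idempotent commuting with a harmonic representation is harmonic.
\end{corollary}
\begin{proof}
The first statement follows from $\|\bE F\|^2\le\bE\|F\|^2$. For the second, the Szeg\H{o} inequality passes to closed subrepresentations and is invariant under similarity. The dual of a direct summand of $\rho$ is similar to a direct summand of $\check\rho$.
\end{proof}

\begin{example}\label{circle}
Take $X=\R/\Z$, so $\rho$ is an invertible operator $T$. If $T$ is harmonic, then after a similarity the metric is $h(x)=e^{xA}$ with $A$ self-adjoint. Equivariance says that $e^{A/2}T$ is a unitary commuting with $A$, so $T$ is normal. Conversely, polar decomposition gives such a metric for every invertible normal operator.

Thus $T$ is similar to a normal operator if and only if there is a constant $C$ with
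\[
 \|\bE F\|^2\le C\,\bE\|T^{-\lfloor x+W_t\rfloor}F\|^2,\qquad
 \|\bE F\|^2\le C\,\bE\|(T^*)^{\lfloor x+W_t\rfloor}F\|^2
\]
for all $x\in[0,1)$, $t\ge0$ and $F\in\mathcal O_t(H)$.
\end{example}

\begin{remark}
For a $C^*$-algebra $B$, the theorem applies to $B^{**}$, and this enlargement is necessary. Consider
\[
 T(s)=\begin{pmatrix}1+s&s\sin(1/s)\\0&1\end{pmatrix}\in C([0,1],\mathrm{Mat}_2(\Cx)).
\]
For $s>0$, its eigenlines are spanned by $(1,0)$ and $(-\sin(1/s),1)$. They can be made orthogonal by a bounded measurable family of similarities with bounded inverses, but not by one which is continuous at $0$.
\end{remark}

\section{Approximate solutions and the Liouville property}\label{approxsn}

In this section $B$ is any $C^*$-algebra.

\subsection{The least tension}

\begin{definition}
Set $\tau(\rho):=\inf_h\tau(h)$, where $h$ ranges over the $B$-valued metrics on $\rho$.
\end{definition}

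The following is analogous to the formula of Gaubert and Vigeral \cite{GV} for the escape rate of a non-expansive map.

\begin{theorem}\label{minimax}
For every solution of the heat equation, $\tau(\rho)=\lim_{t\to\infty}t^{-1}d_T(h_t,h_0)$.
\end{theorem}
\begin{proof}
By Proposition \ref{existence}, $d_T(h_t,h_0)$ is subadditive in $t$, so the limit exists. The same proposition shows that it is independent of $h_0$ and at most $\tau(\rho)$.

Take $\lambda'>\lambda$, both greater than the limit, and $T>0$ with $d_T(h_T,h_0)\le\lambda T$. The metric $k=\int_0^Te^{\lambda t}h_t\,dt$ satisfies
\[
 Q(k)\ge\int_0^Te^{\lambda t}\pd_th_t\,dt=e^{\lambda T}h_T-h_0-\lambda k\ge-\lambda k .
\]
In the same way there is a metric $l$ on $\check\rho$ with $Q(l)\ge-\lambda l$, so $Q(l^{-1})\le\lambda l^{-1}$.

We combine these using \eqref{flow} with $a=\eps k$ and $b=\eps l$. Put $g_-=a/\lambda'$ and $g_+=\lambda'b^{-1}$. For small $\eps>0$ we have $g_-\le g_+$, and
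\begin{align*}
 Q(g_-)+a-g_-bg_-&\ge(\lambda'-\lambda)g_--g_-bg_-\ge0,\\
 Q(g_+)+a-g_+bg_+&\le(\lambda-\lambda')g_++a\le0 .
\end{align*}
So the solution $g_t$ of \eqref{flow} starting at $g_-$ stays between $g_-$ and $g_+$.

Choose $\kappa,C>0$ with $a\ge\kappa g_+$ and $g_+\le(1+C)g_-$, and let $c(t)=1+Ce^{-\kappa t}$. For any solution $g'$ between $g_-$ and $g_+$, the family $cg'$ is a supersolution, because
\[
 \pd_t(cg')-Q(cg')-a+c^2g'bg'=\dot c\,g'+(c-1)a+(c^2-c)g'bg'\ge0 .
\]
Applying Lemma \ref{comparison} to $g$ and its time translates gives $d_T(g_{t+s},g_t)\le\log c(t)$ for all $s\ge0$. Hence $g_t$ converges in norm. By Proposition \ref{interior} and interpolation it converges smoothly, to a metric $g$ with $Q(g)=gbg-a$.

Since $g_-\le g\le g_+$, we have $0\le a\le\lambda'g$ and $0\le gbg\le\lambda'g$. Therefore $\tau(g)\le\lambda'$.
\end{proof}

\subsection{Weighted regular representations}

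\begin{definition}\label{weighted}
Call a smooth function $u\co\tX\to\R$ \emph{admissible} if all its derivatives of positive order are bounded. Let $H_u$ be the $\ell^2$-space of $\Gamma$ with weights $e^{u(\gamma o)}$. Define a representation $\rho_u$ on $H_u$, and a metric $h_u$ on $\rho_u$, by
\[
 (\rho_u(g)\xi)(\gamma)=\xi(\gamma g),\qquad
 \ip{h_u(x)\xi}{\xi}=\sum_{\gamma\in\Gamma}e^{u(\gamma x)}|\xi(\gamma)|^2 .
\]
\end{definition}

Thus $h_u(x)$ is diagonal, with entries $e^{u(\gamma x)-u(\gamma o)}$. Admissibility makes each $\rho_u(g)$ bounded and $h_u$ smooth in norm. By interior estimates, bounded harmonic functions are admissible, and any Lipschitz function $u$ is at bounded distance from the admissible function $P_1u$.

\begin{lemma}\label{weightedflow}
For admissible $u$, the metric $h_u$ is harmonic if and only if $u$ is. The representation $\rho_u$ is harmonic if and only if $\sup_t\|P_tu-u\|_\infty<\infty$. Moreover,
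\[
 \tau(\rho_u)=\lim_{t\to\infty}t^{-1}\|P_tu-u\|_\infty .
\]
\end{lemma}
\begin{proof}
The operator $h_u^{-1}Q(h_u)$ is diagonal with entries $\frac12\Delta u(\gamma x)$. On bounded time intervals, the function $P_tu-u=\frac12\int_0^tP_s\Delta u\,ds$ is bounded with all its derivatives. The solution of the heat equation starting at $h_u$ is therefore diagonal with entries $e^{P_tu(\gamma x)-u(\gamma o)}$. Its distance from $h_u$ is $\|P_tu-u\|_\infty$, so we may apply Theorems \ref{main} and \ref{minimax}.
\end{proof}

\subsection{The Liouville property}

\begin{lemma}\label{drift}
Let $e$ be the distance function on $\tX$ of any Riemannian metric lifted from $X$, and put $a_t(x)=\bE\,e(x,x_t)$. Then $\osc(a_t)$ is bounded independently of $t$, and $a_t/t$ converges uniformly to a constant $\ell(e)$.
\end{lemma}
\begin{proof}
The function $a_t$ is $\Gamma$-invariant. The Markov property and the triangle inequality show that $\sup a_t$ is subadditive, and that $|a_{t+1}-P_1a_t|\le\sup a_1$. The heat kernel of $X$ is strictly positive, so $P_1$ contracts the oscillation of functions on $X$ by a fixed factor less than one.
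\end{proof}

Write $\ell(X):=\ell(\dist)$. We say that $\tX$ is \emph{Liouville} if its bounded harmonic functions are constant. By \cite{KL}, this holds if and only if $\ell(X)=0$. For a metric $h$, let $\Lip(h)$ be its Lipschitz constant as a map to $(B_{++},d_T)$. This is finite because $X$ is compact.

\begin{theorem}\label{liouville}
Every metric $h$ on $\rho$ satisfies $\tau(\rho)\le\ell(X)\Lip(h)$. The following are equivalent:
\begin{enumerate}
\item $\tX$ is Liouville;
\item $\tau(\rho)=0$ for every representation $\rho$ of $\Gamma$ in every $C^*$-algebra;
\item every harmonic metric on a unitary representation of $\Gamma$ is constant.
\end{enumerate}
\end{theorem}
\begin{proof}
Start the heat equation at $h$. We have $h(x_t)\le e^uh(x)$ for $u=\Lip(h)\,\dist(x,x_t)$. Theorem \ref{formula} and Lemma \ref{outer} give $h_t(x)\le e^{\bE u}h(x)$. The same argument applies to $h^{-1}$, so Theorem \ref{minimax} gives the inequality. In particular, (1) implies (2).

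For the converse, take an admissible $u$ at bounded distance from $\dist(o,-)$. Then $P_tu(o)/t\to\ell(X)$, so $\tau(\rho_u)\ge\ell(X)$ by Lemma \ref{weightedflow}. Thus (2) implies (1).

If $u$ is a bounded harmonic function, the formula of Definition \ref{weighted} defines a harmonic metric on the regular representation $\ell^2(\Gamma)$. So (3) implies (1).

Finally, assume (1), and let $h$ be a harmonic metric on a unitary representation. We may assume that $B=L(H)$. There is a constant $c\in B_{++}$ with $s:=d_T(h,c)<\infty$, and by \eqref{symm} we may take $c=1$. The functions $h$ and $h^{-1}$ are bounded and subharmonic. So $P_th$ and $P_t(h^{-1})$ increase to limits $p,p'$ with bounded harmonic matrix coefficients, and these limits are constant.

Since $p+p'\le2\cosh s$, Lemma \ref{kantorovich} shows that $h$ lies within $\log\cosh s$ of a constant. This argument uses only boundedness of $h^{\pm1}$, so it can be repeated. The iterates of $s\mapsto\log\cosh s$ tend to zero, so $h$ is constant.
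\end{proof}

\subsection{Flat tori}

On a flat torus, the suggestion of \cite[Remark 3.12]{Pri} holds for all representations.

\begin{proposition}\label{tori}
If $X$ is a flat torus, then every solution of the heat equation satisfies
\[
 \Lip(h_t)\le\Lip(h_0),\qquad\tau(h_t)\le\tfrac12\Lip(h_0)\sqrt{m/t}.
\]
The representations $\rho_t=h_t(o)^{1/2}\rho\,h_t(o)^{-1/2}$ are the monodromy of an asymptotic homomorphism, in the sense of a $*$-homomorphism
\[
 E^J_X\to C_b([1,\infty),B)/C_0([1,\infty),B).
\]
\end{proposition}
\begin{proof}
By Theorem \ref{formula} and Brownian scaling, $h_t(x)$ is the Szeg\H{o} mean of $h_0(x+\sqrt t\,W_1)$. Since $\bE|W_1|\le\sqrt m$, Lemma \ref{outer} gives
\[
 d_T(h_t(x),h_s(y))\le\Lip(h_0)\big(|x-y|+\sqrt m\,|\sqrt t-\sqrt s|\big).
\]
Both estimates follow, as does boundedness of $t\mapsto\rho_t(\gamma)$ for each $\gamma$.

The same inequality lets us apply Proposition \ref{interior} to $h_t(o)^{-1/2}h_s(x)h_t(o)^{-1/2}$, for $s\in[t-1,t]$ and $x$ in a fixed ball, with constants independent of $t\ge1$. Taking $s=t$ thus gives a metric on $(\rho_t)_t$ with values in $C_b([1,\infty),B)$, equal to $1$ at $o$. It is harmonic modulo $C_0([1,\infty),B)$.
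\end{proof}

\section{Riemann surfaces}\label{curvesn}

\subsection{A Torelli theorem}

In finite rank, the class of harmonic representations depends only on $\Gamma$. In infinite rank it determines the conformal structure.

We will use Thurston's inequality \cite[Theorem 19]{Bon}, in the following form. Let $X,X'$ be hyperbolic structures on a closed surface, with distance functions $d,d'$ on the universal cover. Let $I(X,X')$ be the limit as $r\to\infty$ of the mean of $r^{-1}d'(x,\exp_x(r\xi))$ over the unit tangent bundle of $X$. Equivalently, $I(X,X')=i(L_X,L_{X'})/i(L_X,L_X)$ for the Liouville currents $L_X,L_{X'}$. Then $I(X,X')\ge1$, with equality only if $X=X'$ in Teichm\"uller space.

\begin{theorem}\label{torelli}
Let $X,X'$ be complex structures on a closed oriented surface of genus at least two. If every Hilbert space representation of $\Gamma$ which is harmonic on $X$ is also harmonic on $X'$, then $X=X'$ in Teichm\"uller space.

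In particular, the pro-$C^*$-algebra $E^J_X$ and the homomorphism $\Gamma\to(E^J_X)^\times$ determine the marked Riemann surface.
\end{theorem}
\begin{proof}
Give $X,X'$ their hyperbolic metrics, and let $x_t$ be Brownian motion for $X$. We claim that for $e\in\{d,d'\}$,
\begin{equation}\label{additive}
 \bE\,e(y,x_t)=e(y,x)+t\,\ell(e)+O(1),
\end{equation}
uniformly in $x,y$ and $t$.

Let $\alpha$ be the $d$-angle at $x$ between $y\ne x$ and $x_t$. It is uniformly distributed in $[0,\pi]$. The hyperbolic law of cosines gives
\[
 0\le d(y,x)+d(x,x_t)-d(y,x_t)\le\log2-2\log\sin(\alpha/2),
\]
so the Gromov product of $y$ and $x_t$ at $x$ has bounded mean. A quasi-isometry of hyperbolic planes changes Gromov products by bounded multiplicative and additive constants \cite[Ch.~5]{GH}. The same bound on the mean therefore holds for $d'$, with a different constant. In the notation of Lemma \ref{drift}, this says that
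\[
 \bE\,e(y,x_t)=e(y,x)+a_t(x)+O(1).
\]
The Markov property now gives $a_{s+t}=a_s+P_sa_t+O(1)$. Since $\osc(a_t)$ is bounded, $a_{s+t}=a_s+a_t+O(1)$. Hence $a_t=t\,\ell(e)+O(1)$, proving \eqref{additive}.

Take an admissible function $u$ at bounded distance from
\[
 \ell(d')\,d(o,-)-\ell(d)\,d'(o,-).
\]
By \eqref{additive}, $P_tu-u$ is uniformly bounded. So $\rho_u$ is harmonic on $X$ by Lemma \ref{weightedflow}, and hence on $X'$.

Let $P'_t$ and $\ell'$ be the semigroup and drift for $X'$. Then $P'_tu(o)$ is bounded, again by Lemma \ref{weightedflow}. Dividing by $t$ and taking the limit gives
\[
 \ell(d')\,\ell'(d)=\ell(d)\,\ell'(d').
\]
Hyperbolic Brownian motion is rotationally symmetric, with $\ell(d)=\ell'(d')=\frac12$. Thus $\ell(d')=\frac12I(X,X')$ and $\ell'(d)=\frac12I(X',X)$. We conclude that $I(X,X')I(X',X)=1$, and Thurston's inequality gives $X=X'$.

For the last statement, the harmonic representations are those similar to restrictions to $\Gamma$ of $*$-representations of $E^J_X$.
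\end{proof}

\subsection{Limits of the correspondence}

In finite rank, uniqueness of harmonic metrics and the Siu--Sampson theorem are proved by integrating a trace by parts. Both fail for $L(H)$. A related failure, for holomorphic endomorphisms of projectively flat Hilbert bundles, was found by Liu and Ma \cite{LM}.

\begin{proposition}\label{failure}
Let $Y$ be a compact Riemann surface of genus at least two.
\begin{enumerate}
\item The regular representation of $\pi_1(Y)$ has two pluriharmonic metrics whose Higgs bundles are not isomorphic.
\item The regular representation of $\pi_1(Y\times Y)$ has a metric which is harmonic for the product K\"ahler form, but not pluriharmonic.
\item For the algebras representing the pluriharmonic functors, the canonical map $E^J_{Y\times Y}\to E^J_Y\hat\otimes E^J_Y$ is not an isomorphism.
\end{enumerate}
\end{proposition}
\begin{proof}
Identify $\tilde Y$ with the unit disc. For bounded harmonic $u$, we may regard $h_u$ as a metric on the regular representation. Its Higgs field is diagonal, with entries $-\frac12\gamma^*\pd u$. It is pluriharmonic exactly when $\pd\bar\pd u=0$.

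For (1), take $u=0$ and $u=\re z$. The Higgs field vanishes for the first but not for the second. For (2), take $u=\re(z\bar w)$.

For (3), take $u=\re(zw)$. If the map were an isomorphism, then $\rho_u(g,1)$ would commute with $\rho_u(1,g')^*\rho_u(1,g')$ for all $g,g'$. The latter operator is diagonal, and its entry at $(\gamma,\gamma')$ is
\[
 \exp\re\big((\gamma o)\,(\gamma'g'^{-1}o-\gamma'o)\big).
\]
This would have to be independent of $\gamma$. For $g'\ne1$ it is not, since the orbit of $o$ does not lie on a real line.
\end{proof}

\subsection{Elliptic curves}

By \cite[Corollary 3.17]{Pri}, the residually finite-dimensional quotient of $E^J_X$ is commutative when $X$ is a complex torus. The construction above gives nothing more here, since $\Cx$ is Liouville. We instead use an infinite chain of line bundles, and the Sobolev inequality on $\Cx\times\Z$.

\begin{lemma}\label{toda}
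Put $f_0(z)=z$, and $f_n=1$ for $n\ne0$. There are smooth functions $y_n\co\Cx\to\R$, for $n\in\Z$, such that the functions $v_n:=1-|f_n|^2e^{y_n}$ satisfy
\[
 \Delta y_n=v_{n+1}-2v_n+v_{n-1},\qquad0\le v_n\le1,\qquad\sum_n\int_{\Cx}v_n^6<\infty .
\]
\end{lemma}
\begin{proof}
Write $w_n=y_n+\log|f_n|^2$. For an integer $R\ge1$, we first solve the equations for $|n|<R$ on the disc $|z|<R$. We impose $w_n=0$ on the boundary circle, and set $v_n=0$ for $|n|\ge R$.

If we replace each $v_n$ with $\max(v_n,0)$, the right-hand side is bounded, so Schauder's fixed point theorem gives a solution. The function $w_n$ is then subharmonic on $\{w_n>0\}$, so this set is empty. Thus $0\le v_n\le1$, and we have a smooth solution of the original equations.

As distributions, $\Delta w_n=v_{n+1}-2v_n+v_{n-1}$, with an extra term $4\pi\delta_0$ when $n=0$. We pair this with $v_n$ and sum over $n$. Since $v_0(0)=1$ and $|\nabla v_n|^2\le e^{w_n}|\nabla w_n|^2$, we get
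\[
 \sum_n\int\big(|\nabla v_n|^2+(v_{n+1}-v_n)^2\big)\le4\pi .
\]
Extend $v_n$ by zero and interpolate linearly in $n$. The Sobolev inequality on $\R^3$ then bounds $\sum_n\int v_n^6$ independently of $R$.

Now let $R\to\infty$. Each $y_n$ has $|\Delta y_n|\le2$ and is locally bounded above, uniformly in $R$. By Harnack's inequality, it is either locally bounded or tends to $-\infty$ locally uniformly along a subsequence. The second case would make $\int v_n^6$ unbounded. Elliptic estimates and a diagonal argument now give the required limit.
\end{proof}

\begin{proposition}\label{elliptic}
For every elliptic curve $X$, there is a harmonic Hilbert bundle on $X$ with $[\theta,\theta^*]\ne0$. Hence $E^J_X$ is not commutative.
\end{proposition}
\begin{proof}
Take the functions of Lemma \ref{toda}. Solve $\Delta u_0=v_0-v_{-1}$ on $\Cx$, and define $u_n$ by $u_{n+1}-u_n=y_n$. Then $\Delta u_n=v_n-v_{n-1}$ for all $n$.

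Let $L_n$ be the trivial holomorphic line bundle on $\Cx$, with a generator $e_n$ of squared norm $e^{u_n}$, and put $\theta e_n=\frac12f_ne_{n+1}\,dz$. On $L_n$, the curvature is $-\frac14\Delta u_n\,dz\wedge d\bar z$, while
\[
 [\theta,\theta^*]=\tfrac14(v_n-v_{n-1})\,dz\wedge d\bar z .
\]
So Hitchin's equation holds. If $[\theta,\theta^*]$ vanished, then $v_n$ would be independent of $n$, and hence zero by the $L^6$ bound. This contradicts $v_0(0)=1$.

The curvatures and the norms of $\theta$ are bounded uniformly in $n$ and $z$. On each unit disc, Newtonian potentials therefore give holomorphic frames for the $L_n$ whose logarithmic norms are uniformly bounded. In these frames, $\theta$ and the transition functions are uniformly bounded holomorphic functions. Hitchin's equation then gives uniform interior bounds for all derivatives of the metrics.

Write $X=\Cx/\Gamma$. The Hilbert sum of the bundles $\gamma^*L_n$, for $\gamma\in\Gamma$ and $n\in\Z$, is thus a harmonic bundle which is smooth in norm. It descends to $X$, with $\Gamma$ permuting the summands.

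If $E^J_X$ were commutative, every harmonic bundle would be induced from one with commutative coefficients. It would then satisfy $[\theta,\theta^*]=\vartheta\wedge\vartheta=0$.
\end{proof}

\end{document}
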